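\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\def\psl{\mathrm{PSL}(2,\mathbb R)}
\def\tG{\widetilde G}
\def\Par{\mathrm{Par}}
\def\id{\mathrm{id}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cH{\mathcal H}
\def\cR{\mathcal R}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{Connected components of the space of type-preserving actions on the circle}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the connected components of the space of type-preserving representations of a punctured surface group into $\mathrm{Homeo}_+(S^1)$, extending the classification obtained by Ryu and Yang for $\psl$. The same relative Euler classes and signs occur. They index the components in genus zero and whenever both signs are present. Otherwise there can be exotic components, finitely many in genus at least two and infinitely many in genus one, and we list all of them. For non-zero Euler class, we obtain the same classification for $C^r$ actions, and we compute the weak homotopy type in genus zero and when both signs are present.
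\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=\mathrm{Homeo}_+(S^1)$, with the uniform topology. The Euler class of a representation of a closed surface group obeys the same bound whether the target is $\psl$ \cite{milnor} or the much larger group $G$ \cite{wood}. The connected components behave differently. For $\psl$ they are indexed by the Euler class, by a theorem of Goldman \cite{goldman}. For $G$, Mann \cite{mann} found at least $k^{2g}+1$ components of Euler class $(2g-2)/k$ in genus $g\geqslant2$, for each divisor $k\geqslant2$ of $2g-2$. See \cite{bowden} for smooth actions, and \cite[Question 1.7]{MW} for the classification problem.

This article concerns punctured surfaces. Let $\Sigma=\Sigma_{g,p}$ be the oriented surface of genus $g$ with $p\geqslant1$ punctures, with $\chi(\Sigma)<0$ and
$$\pi_1(\Sigma)=\langle a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_p\mid [a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_p\rangle.$$
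A representation into $\psl$ that makes every $c_j$ parabolic has a relative Euler class $n\in\Z$ and a sign $s\in\{\pm1\}^p$. Write $\cR^s_n$ for the space of those with given $(n,s)$, and $p_\pm$ for the number of entries $\pm1$ of $s$. Settling a conjecture of Kashaev \cite{kashaev}, Ryu and Yang \cite[Theorems 1.1 and 1.2]{RY} proved that $\cR^s_n$ is connected or empty. They also showed that it is non-empty exactly when the generalized Milnor--Wood inequality
\begin{equation}\label{MW}
\chi(\Sigma)+p_+\leqslant n\leqslant-\chi(\Sigma)-p_-
\end{equation}
holds, or $g=0$ and
\begin{equation}\label{exc}
n=0\text{ and }1\in\{p_+,p_-\},\qquad\text{or}\qquad n=\pm1\text{ and }s=(n,\dots,n).
\end{equation}
Kim and Wan \cite{KW} count these components by another method, and Mondello \cite{mondello} describes the corresponding character varieties for $n\neq0$.

We carry this classification over to $G$. Call an element of $G$ \emph{parabolic} if it has exactly one fixed point, or equivalently if it is conjugate to a parabolic element of $\psl$. Call $\phi:\pi_1(\Sigma)\to G$ \emph{type-preserving} if every $\phi(c_j)$ is parabolic. The space $\cH(\Sigma)$ of these representations is a disjoint union of open subspaces $\cH_n^s\supset\cR_n^s$; see Section \ref{conv}. The \emph{rotation vector} of $\phi$ is the element of $(\R/\Z)^{2g}$ formed by the rotation numbers of $\phi(a_1),\dots,\phi(b_g)$.

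\begin{theorem}\label{main1}
Let $g\geqslant1$. Then $\cH_n^s$ is non-empty if and only if \eqref{MW} holds. In this case, call the connected component containing $\cR_n^s$ principal, and the other components exotic. Exotic components exist if and only if $s=(\epsilon,\dots,\epsilon)$ is constant and
$$kn=\epsilon(2-2g)\quad\text{for some integer }k\geqslant2.$$
When this holds, they are as follows.
\begin{enumerate}[(1)]
\item If $g\geqslant2$, there are exactly $k^{2g}$ of them, one for each $v\in(\frac1k\Z/\Z)^{2g}$.
\item If $g=1$, so that $n=0$, there is exactly one for each pair $(k,v)$ with $k\geqslant2$ and $0\neq v\in(\frac1k\Z/\Z)^2$.
\end{enumerate}
In both cases the rotation vector equals $v$ throughout the component.
\end{theorem}

\begin{theorem}\label{main2}
Let $g=0$. Then $\cH^s_n$ is non-empty if and only if \eqref{MW} or \eqref{exc} holds, and it is then path-connected.
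\end{theorem}

\begin{corollary}\label{count}
The number of connected components of $\cH(\Sigma)$ is $2^p(p-3)+2p+2$ if $g=0$, is countably infinite if $g=1$, and for $g\geqslant2$ equals
$$2^p(4g+p-3)+2\sum_{k\mid 2g-2,\ k\geqslant2}k^{2g}.$$
\end{corollary}

In many cases we obtain the whole weak homotopy type, in which the defect of \eqref{MW} appears as a dimension. Let $\mathbb T^N_{(d)}$ be the $d$-skeleton of $\mathbb T^N=(S^1)^N$, for the product of the cell structures with one vertex and one edge.

\begin{theorem}\label{main3}
Let $n>0$ and $p_+\geqslant1$, and assume that $p_-\geqslant1$ or $g=0$. Then $\cH^s_n$ and $\cH^{-s}_{-n}$ are weakly homotopy equivalent to
$$\mathbb T^{p_-+1}\times\mathbb T^{2g+p_+-1}_{(d)},\qquad d=-\chi(\Sigma)-p_--n.$$
\end{theorem}

\begin{theorem}\label{main4}
Let $n\neq0$ and $1\leqslant r\leqslant\infty$. Give the set of representations in $\cH_n^s$ with values in $\mathrm{Diff}^r_+(S^1)$ the $C^r$ topology. Then its inclusion into $\cH^s_n$ is a homotopy equivalence. In particular, for $n\neq0$, Theorems \ref{main1}, \ref{main2} and \ref{main3} hold for $C^r$ actions.
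\end{theorem}

\begin{remark}
The proofs show that all components are path-connected, except possibly the two principal ones with $g\geqslant1$, $n=0$ and $s$ constant. For those we prove only connectedness. We use \cite{RY} for the existence statements and to single out the principal component.
\end{remark}

\begin{remark}
The proof does not use pants decompositions. It replaces the parabolic condition by open inequalities, by distributing one peripheral element over the corners of a fundamental polygon. This is a discrete version of the transport of curvature used for confoliations \cite{ET}. Bounding words in circle homeomorphisms by step functions is a technique of Calegari and Walker \cite{CW}. For constant $s$ we arrive at the holonomy inequality of contact structures transverse to a circle bundle. Theorem \ref{thmZ} is thus a counterpart of Giroux's classification of these structures \cite[Th\'eor\`eme 3.1]{giroux}, and our chains imitate his Legendrian fibers. No result of contact topology is used.
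\end{remark}

Section 2 collects conventions and elementary lemmas, and Section 3 gives the reduction to inequalities and proves Theorem \ref{main4}. Section 4 treats the case where both signs occur. Section 5 studies the inequality that governs constant signs, and Section 6 completes the proofs.

\section{Preliminary}

\subsection{The relative Euler classes and the signs}\label{conv}

Let $S^1=\R/\Z$, let $T(y)=y+1$, and let $\tG$ be the group of increasing homeomorphisms of $\R$ commuting with $T$. It is a convex set, closed under pointwise maximum and minimum. We write $f\leqslant h$, or $f<h$, when the inequality holds at every point. Both relations are invariant under left and right multiplication. The translation number $\tau:\tG\to\R$ is continuous, monotone and conjugation invariant. We use the same letter for a point or a homeomorphism of $S^1$ and for a lift, when the choice is immaterial.

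For $x\in S^1$ and $\epsilon=\pm1$, let $\Par^\epsilon(x)$ be the set of $f\in\tG$ such that $\epsilon(f(y)-y)\geqslant0$ for all $y$, with equality exactly on $x+\Z$. This set is convex and closed under composition, and it contains any element lying between two of its elements. Each parabolic element of $G$ has a unique lift in some $\Par^\epsilon(x)$, and the lift, $\epsilon$ and $x$ vary continuously.

For $\rho=(a_1,b_1,\dots,a_g,b_g)\in G^{2g}$, whose entries we call the \emph{generators}, put
$$W=W(\rho)=[a_1,b_1]\cdots[a_g,b_g]=w_1w_2\cdots w_{4g}\in\tG.$$
Here $[a,b]=aba^{-1}b^{-1}$, the lifts are arbitrary, and the $w_l$ are the letters of the word. Then $\cH_n^s$ is the space of tuples $(\rho,c_1,\dots,c_p)$ with $c_j\in\Par^{s_j}(x_j)$ for some $x_j$, and
$$Wc_1\cdots c_p=T^n.$$
If $y\in S^1$ is identified with the line through $(\cos\pi y,-\sin\pi y)$, this agrees with the conventions of \cite{RY}.

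Conjugation by $y\mapsto-y$ identifies $\cH_n^s$ with $\cH_{-n}^{-s}$. The move $(c_j,c_{j+1})\mapsto(c_jc_{j+1}c_j^{-1},c_j)$ allows us to permute the entries of $s$. Both operations preserve the $\psl$-representations. A representation with a global fixed point in $S^1$ has $n=0$.

\subsection{Three elementary lemmas}

\begin{lemma}\label{convex}
Let $B$ be metrizable and let $E\subset B\times\tG^N$. If $E\to B$ has convex fibers and has a continuous section near each point of $B$, then it is a homotopy equivalence.
\end{lemma}
\begin{proof}
A partition of unity gives a global section, onto which $E$ retracts along straight lines.
\end{proof}

\begin{lemma}\label{semi}
Let $h:\R\to\R$ be continuous, non-decreasing and commute with $T$, and put $h_t=(1-t)\id+th\in\tG$ for $0\leqslant t<1$. If $f,f'\in\tG$ satisfy $hf=f'h$, then $h_tfh_t^{-1}\to f'$ as $t\to1$.
\end{lemma}
\begin{proof}
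Both $h_tf$ and $f'h_t$ converge uniformly to $hf$.
\end{proof}

For $(\rho,x)\in G^{2g}\times\mathbb T^p$, let $\nu=\nu(\rho,x_p)$ be the number of generators that do not fix $x_p\in S^1$.

\begin{lemma}\label{codim}
Let $g\geqslant1$, and let $O\subset G^{2g}\times\mathbb T^p$ be open. Then $O\cap\{\nu\geqslant2g-1\}$ is dense in $O$, and it is connected if $O$ is.
\end{lemma}
\begin{proof}
Record a generator $h$ by the point $h(x_p)-x_p\in S^1$ and the element $y\mapsto h(y+x_p)-h(x_p)$ of the stabilizer of $0$ in $\tG$. This writes the ambient space as the product of a torus and a convex set. The locus $\nu\leqslant2g-2$ lies over a finite union of subtori of codimension two. Hence every point has arbitrarily small neighborhoods that meet the complement of this locus in a dense connected set.
\end{proof}

\subsection{Fuchsian representations}

We need two known facts. First, let $P$ be a compact hyperbolic surface with geodesic boundary curves $\beta_i$, oriented coherently, and lift its holonomy to a homomorphism into $\tG$. The formula for the relative Euler class of a Fuchsian representation \cite{goldman,BIW} reads
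\begin{equation}\label{GB}
\textstyle\sum_i\tau(\beta_i)=-\chi(P),
\end{equation}
for the appropriate one of the two orientations. With the induced orientation, it also applies to every compact $\pi_1$-injective subsurface of a cover of $P$.

Second, we use the extension of Matsumoto's rigidity theorem by Burger, Iozzi and Wienhard \cite[Section 4.5]{BIW}; see also \cite[Corollary 1.2 and Theorem 1.3]{AMN}.

\begin{theorem}\label{BIW}
Let $\phi_0$ be the holonomy of a finite area hyperbolic structure on $\Sigma$, with either orientation. If $\phi\in\cH(\Sigma)$ has the same relative Euler class $\pm\chi(\Sigma)$ as $\phi_0$, then $h\phi(\gamma)=\phi_0(\gamma)h$ for all $\gamma$, for some continuous monotone map $h:S^1\to S^1$ of degree one.
\end{theorem}

\section{Reduction to inequalities}

Let $\cH^*\subset\cH_n^s$ consist of the representations without a global fixed point. Thus $\cH^*=\cH_n^s$ if $n\neq0$. Write $\{y\}\in[0,1)$ for the fractional part. For $x\in\mathbb T^p$ and $\epsilon=\pm1$, put
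$$\ell_\epsilon(x)=\sum_{i=1}^{m-1}\{\epsilon(x_{j_i}-x_{j_{i+1}})\},$$
where $j_1<\dots<j_m$ are the indices $j$ with $s_j=\epsilon$. If $p_+\geqslant1$, let $x_+$ be the coordinate $x_j$ for the last $j$ with $s_j=+1$.

\begin{theorem}\label{red}
Assume that $s_p=-1$. Then $\cH^*$ is homotopy equivalent to the open set $M$ of all $(\rho,x)\in G^{2g}\times\mathbb T^p$ such that
\begin{equation}\label{low}
\nu(\rho,x_p)+\ell_-(x)>-n
\end{equation}
and
\begin{equation}\label{up}
\begin{cases}W>T^n&\text{if }p_+=0,\\ x_+-W^{-1}(x_+)+\ell_+(x)>n&\text{if }p_+\geqslant1.\end{cases}
\end{equation}
\end{theorem}

To prove this, we first describe the products of parabolic elements with prescribed fixed points.

\subsection{Products of parabolic elements}

Fix signs $\epsilon_1,\dots,\epsilon_N$. A \emph{factorization of $D\in\tG$ at $x\in\mathbb T^N$} is an expression $D=d_1\cdots d_N$ with $d_l\in\Par^{\epsilon_l}(x_l)$. In terms of the partial products $f_l=d_1\cdots d_l$, the conditions are $f_0=\id$, $f_N=D$ and
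\begin{equation}\label{partial}
\epsilon_l(f_l-f_{l-1})\geqslant0,\quad\text{with equality exactly on }x_l+\Z.
\end{equation}
In these coordinates the factorizations form a convex set.

Let $\lceil y\rceil_{x_l}$ and $\lfloor y\rfloor_{x_l}$ be the roundings of $y$ up and down to $x_l+\Z$. Let $U$ be obtained from the word $d_1\cdots d_N$ by replacing each positive factor by $\lceil\cdot\rceil_{x_l}$ and each negative factor by $\id$. Let $L$ be obtained by replacing each negative factor by $\lfloor\cdot\rfloor_{x_l}$ and each positive factor by $\id$.

\begin{lemma}\label{prod}
\begin{enumerate}[(1)]
\item Suppose that the $x_l$ are not all equal. Then $D$ has a factorization at $x$ if and only if $L<D<U$. In this case there are factorizations, depending continuously on the data, on a neighborhood of $(x,D)$.
\item Let $(x^m,D^m)\to(x,D)$ with $x$ arbitrary, and suppose that each $D^m$ has a factorization at $x^m$. Then every factorization of $D$ at $x$ is a limit of factorizations of $D^m$ at $x^m$.
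\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each $d_l$ is bounded above by the map replacing it in $U$, with equality only on $x_l+\Z$. As the $d_l$ are strictly increasing, $d_1\cdots d_N(y)\leqslant U(y)$, with equality only if $y$ lifts every $x_l$. So $D<U$, and likewise $L<D$.

Conversely, suppose that $L<D<U$, and pick any $e_l\in\Par^{\epsilon_l}(x_l)$. Consider the sequence $(e_l)^m$ if $\epsilon_l=+1$, and $\id+(e_l-\id)/m$ if $\epsilon_l=-1$. It lies in $\Par^{\epsilon_l}(x_l)$ and increases pointwise to the $l$-th factor of $U$. Increasing limits of continuous increasing functions commute with composition, so the products increase to $U$. By compactness of $S^1$, they eventually exceed $D$. Arguing in the same way for $L$, we obtain $d_l^-\leqslant e_l\leqslant d_l^+$ in $\Par^{\epsilon_l}(x_l)$ with
$$d_1^-\cdots d_N^-<D<d_1^+\cdots d_N^+.$$
Put $F^\pm=d_2^\pm\cdots d_N^\pm$ and $d_1=\max(d_1^-,D(F^+)^{-1})$. Then $d_1^-\leqslant d_1\leqslant d_1^+$, and $d_1^{-1}D=\min((d_1^-)^{-1}D,F^+)$ lies between $F^-$ and $F^+$. Repeating this step, which is the Riesz decomposition in a lattice-ordered group, gives a factorization. The displayed inequalities persist near $(x,D)$ if the $d_l^\pm$ are conjugated by the appropriate small translations. The formulas for the factors are continuous, which proves the last claim.

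(2) Conjugate the given factors by small translations so that their fixed points become $x^m$, and let $f_l$ be the resulting partial products. Let $f'_l$ be those of some factorization of $D^m$ at $x^m$, and put $\delta=\|D^m-f_N\|_\infty$. Condition \eqref{partial} is preserved by adding a constant, and by taking the maximum or minimum of two sequences. Hence $\max(f_l-\delta,\min(f_l',f_l+\delta))$ are the partial products of a factorization of $D^m$. They are within $\delta$ of the $f_l$, and $\delta\to0$ as $m\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{red}}

\begin{proof}
Let $E$ be the space of pairs $(\phi,q)$, where $\phi=(a_i,b_i,c_j)\in\cH_n^s$ has peripheral fixed points $x_1,\dots,x_p$, and $q$ is a sequence
$$c_p=q_0\leqslant q_1\leqslant\dots\leqslant q_{4g+1}=\id$$
in $\tG$ whose consecutive terms agree exactly on $x_p+\Z$. The projection $E\to\cH_n^s$ has convex fibers, and linear interpolation gives a section. So the part $E^*$ of $E$ over $\cH^*$ is homotopy equivalent to $\cH^*$.

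Put $d_l=q_lq_{l+1}^{-1}\in\Par^-(x_p)$, and define $\rho=(a_1',\dots,b_g')$ by
$$a_i'=q_{4i-3}\,a_i\,q_{4i-1}^{-1},\qquad b_i'=q_{4i}\,b_i\,q_{4i-2}^{-1}.$$
Substitution gives
$$[a_i,b_i]=q_{4i-3}^{-1}\big(a_i'\,d_{4i-1}\,b_i'\,d_{4i-2}\,a_i'^{-1}\,d_{4i-3}\,b_i'^{-1}\,d_{4i}\big)\,q_{4i+1}.$$
Write $W=w_1\cdots w_{4g}$ for $W(\rho)$. Then
$$c_p\prod_i[a_i,b_i]=e_0w_1e_1\cdots w_{4g}e_{4g}=\hat e_0\cdots\hat e_{4g}W,$$
where the $e_l$ are the $d_l$ in a fixed different order, and $\hat e_l=(w_1\cdots w_l)e_l(w_1\cdots w_l)^{-1}$. We have $\hat e_l\in\Par^-(y_l)$, where $y_l=w_1\cdots w_l(x_p)$. The defining relation of $\cH_n^s$ becomes
\begin{equation}\label{fact}
c_1\cdots c_{p-1}\,\hat e_0\cdots\hat e_{4g}=T^nW^{-1}=:D.
\end{equation}
All these substitutions can be reversed, since $q_l=d_l\cdots d_{4g}$. Thus $E$ is homeomorphic to the space of $(\rho,x)\in G^{2g}\times\mathbb T^p$ equipped with a factorization \eqref{fact} at $(x_1,\dots,x_{p-1},y_0,\dots,y_{4g})$. As the $q_l$ fix $x_p$, these points of $S^1$ all coincide exactly when $\phi$ has a global fixed point.

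We now compute the conditions $L<D<U$. Fix lifts of $x_p$ and of the generators, so that the $y_l$ are real numbers. Since $L$ is constant on $[y_{4g},y_{4g}+1)$, the inequality $L<D$ is equivalent to $L(y_{4g})<D(y_{4g})=x_p+n$. The roundings at the $y_l$ send $y_{4g}$ to
$$y_0+\sum_{l=1}^{4g}\lfloor y_l-y_{l-1}\rfloor=x_p+\sum_{l=1}^{4g}\lfloor w_l(x_p)-x_p\rfloor=x_p-\nu.$$
Here we used that $\tG$ preserves integer parts of differences. For the same reason, a generator $h$ and its inverse together contribute $\lfloor h(x_p)-x_p\rfloor+\lfloor x_p-h(x_p)\rfloor$, which is $0$ if $h$ fixes $x_p\in S^1$ and $-1$ otherwise. The remaining roundings subtract $\ell_-(x)$. So $L<D$ is equivalent to \eqref{low}.

If $p_+=0$ then $U=\id$. Otherwise $U$ has the constant value $x_++\ell_+(x)$ on $(x_+-1,x_+]$. In both cases $D<U$ is equivalent to \eqref{up}. Finally, if all the points coincide, then \eqref{low} gives $n>0$ while \eqref{up} gives $n<0$, so this does not happen on $M$. By Lemma \ref{prod}(1), $M$ is open and is the image of $E^*$. By Lemma \ref{convex}, $E^*\to M$ is a homotopy equivalence.
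\end{proof}

We say that $\phi\in\cH_n^s$ \emph{lies over} $(\rho,x)$ if this pair arises from $(\phi,q)$ for some $q$. The construction has three further properties.

\begin{lemma}\label{over}
\begin{enumerate}[(1)]
\item The $\rho$ over which a given $\phi$ lies form a connected set, whose closure contains $(\phi(a_1),\dots,\phi(b_g))$.
\item If $\phi\in\cR_n^s$, this set meets $\psl^{2g}$.
\item If $\phi$ lies over $(\rho,x)$ and $(\rho^m,x)\in M$ converges to $(\rho,x)$, then $\phi$ is a limit of elements of $\cH^*$ lying over $(\rho^m,x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the set of $q$ is convex, and $q_1,\dots,q_{4g}$ can be taken arbitrarily close to $\id$. For (2), take them in the one-parameter subgroup through $c_p$. Part (3) follows from Lemma \ref{prod}(2).
\end{proof}

\subsection{Smooth actions}

\begin{proof}[Proof of Theorem \ref{main4}]
By symmetry we may assume that $s_p=-1$. Let $E^r$ and $M^r$ be the $C^r$ versions of $E$ and $M$. As before, $E^r$ is homotopy equivalent to the space of $C^r$ representations. The inclusion $M^r\to M$ is a homotopy equivalence. Indeed, $M$ is open, and an inverse is given by convolving the generators with a mollifier whose width is a sufficiently small continuous function on $M$. It remains to show that $E^r\to M^r$, whose fibers are convex, has local sections.

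Let $D$ be of class $C^r$, with a factorization at a tuple $x$ such that $x_i\neq x_{i+1}$. Approximate the factors uniformly by smooth diffeomorphisms $d_l\in\Par^{\epsilon_l}(x_l)$. Then $D=d_1\cdots d_i\,h\,d_{i+1}\cdots d_N$, where $h$ is $C^r$ and uniformly close to $\id$. Write $h=h'h''$ with $h',h''$ of class $C^r$, uniformly close to $\id$, and equal to $\id$ on fixed small neighborhoods of $x_i$ and $x_{i+1}$ respectively. A parabolic element has displacement bounded away from zero outside a neighborhood of its fixed point. So, for good enough approximations, $d_ih'\in\Par^{\epsilon_i}(x_i)$ and $h''d_{i+1}\in\Par^{\epsilon_{i+1}}(x_{i+1})$. This gives a $C^r$ factorization.

For data near $(x,D)$, conjugate its factors by small translations. The error $h$ is now $C^r$-small. It is absorbed in the same way, and continuously, by taking $h''=\id+\eta\cdot(h-\id)$, where $\eta$ is a smooth periodic function equal to $1$ near $x_i$ and to $0$ near $x_{i+1}$.
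\end{proof}

\section{Punctures of both signs}

\subsection{Trajectories}\label{traj}

For $t\in\Z$ and $m\geqslant0$, let
$$K_{t,m}=\Big\{(\rho,z,\theta)\in G^{2g}\times S^1\times\mathbb T^m\ \Big|\ W(z)-z+\sum_j\{\theta_j\}>t\Big\}.$$

\begin{proposition}\label{K}
With $N=2g+m$, the space $K_{t,m}$ is weakly homotopy equivalent to $S^1\times\mathbb T^N_{(N-t-1)}$. In particular, it is non-empty if and only if $t\leqslant N-1$, and it is then path-connected.
\end{proposition}

The proof uses coordinates that will be needed again in Section 5. Given lifts of the generators, the \emph{trajectory} of $z\in\R$ is defined by $z^{4g}=z$ and $z^{l-1}=w_l(z^l)$. Each generator $h$ occurs as $w_l=h$ and $w_{l+2}=h^{-1}$ for one $l$. The only condition that the trajectory imposes on $h$ is that it send
\begin{equation}\label{AB}
(A,B)=(z^{l+1},z^l)\quad\text{to}\quad(A',B')=(z^{l+2},z^{l-1}).
\end{equation}
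Such an $h$ exists if and only if $\lambda_h=(\alpha_h,\alpha_h')=(B-A,B'-A')$ lies in
$$\widetilde\Lambda=\bigcup_{j\in\Z}\big(\{j\}^2\cup(j,j+1)^2\big).$$
Call $\lambda_h$ \emph{degenerate} if it is integral. The point $z$ and the pairs $\lambda_h$ are linear coordinates on the space $\R^{4g+1}$ of tuples $(z^l)$, and
$$W(z)-z=z^0-z^{4g}=\sum_h(\alpha_h'-\alpha_h).$$

\begin{proof}[Proof of Proposition \ref{K}]
The map $\tG^{2g}\times\R\to\widetilde\Lambda^{2g}\times\R$ has convex fibers. Piecewise linear interpolation of \eqref{AB} gives a section, which is continuous also at degenerate points. Changing the lift of one generator of a handle by $T$ translates the pair $\lambda$ of the other by $\pm(1,1)$. The section and the straight-line retraction onto it are equivariant under changes of lifts. Let $\Lambda=\widetilde\Lambda/\Z$, the open unit square with one point added at two opposite corners. Then $K_{t,m}$ is homotopy equivalent to $S^1\times\{F>t\}$, where
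$$F=\sum_h(\alpha_h'-\alpha_h)+\sum_j\{\theta_j\}$$
is a lower semicontinuous function on $\Lambda^{2g}\times\mathbb T^m$.

Let $\mu$ count the non-degenerate $\lambda_h$ and the non-zero $\theta_j$. For $\sigma\geqslant1$, apply the maps $(\alpha,\alpha')\mapsto(\alpha^\sigma,1-(1-\alpha')^\sigma)$ and $\theta\mapsto1-(1-\theta)^\sigma$, in coordinates in $[0,1]$. As $\sigma\to\infty$, $F$ increases to $\mu$. This deformation preserves the open set $\{F>t\}$ and carries each compact subset of $\{\mu>t\}$ into it. So $\{F>t\}\subset\{\mu>t\}$ is a weak homotopy equivalence.

Retracting each square onto its diagonal, we see that $\{\mu>t\}$ is homotopy equivalent to the set of points of $\mathbb T^N$ with at least $t+1$ non-zero coordinates. For $t<0$ this is $\mathbb T^N$. For $t\geqslant0$, multiply the distances of all coordinates from $0$ by a growing common factor, truncating at $1/2$, until $t+1$ of them equal $1/2$. This is a deformation retraction onto a copy of $\mathbb T^N_{(N-t-1)}$.
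\end{proof}

\subsection{Connectedness}

\begin{theorem}\label{mixed}
Suppose that $p_+,p_-\geqslant1$. If $\cH_n^s$ is non-empty, then it is path-connected, and either \eqref{MW} holds, or $g=0$ and \eqref{exc} holds. If $n>0$, it has the weak homotopy type stated in Theorem \ref{main3}.
\end{theorem}

\begin{proof}
We may assume that $n\geqslant0$, $s_{p-1}=+1$ and $s_p=-1$. Let $O$ be the open set defined by \eqref{up} alone. Using $z=W^{-1}(x_+)$ and the differences occurring in $\ell_+$ as coordinates, we have
$$O\cong K_{n,p_+-1}\times\mathbb T^{p_-}.$$

If $n>0$, then \eqref{low} is automatic and $M=O$. Proposition \ref{K} gives the weak homotopy type, and shows that $\cH_n^s$ is non-empty only if $n\leqslant2g+p_+-2=-\chi(\Sigma)-p_-$. The other half of \eqref{MW} holds because $\chi(\Sigma)+p_+=2-2g-p_-\leqslant1$.

Now let $n=0$. Then \eqref{MW} holds unless $g=0$ and $1\in\{p_+,p_-\}$, which is a case of \eqref{exc}. If $g\geqslant1$, then $M$ lies between $O\cap\{\nu\geqslant2g-1\}$ and $O$, so it is connected by Lemma \ref{codim}. If $g=0$, then $M\cong K_{0,p_+-1}\times K_{0,p_--1}$, which is connected if $p_\pm\geqslant2$ and empty otherwise. Being open, $M$ is locally path-connected. So $\cH^*$ is path-connected or empty.

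Next consider the representations with a global fixed point. After conjugating by rotations, this point is $0$. The elements other than $c_{p-1},c_p$ then range over a convex set, and they determine $D=c_{p-1}c_p$. The only constraint on $c_{p-1}$ is that it fix $0$ and exceed $\max(\id,D)$ outside $\Z$. This is a convex condition, with the continuous solution $c\circ\max(\id,D)$ for a fixed $c\in\Par^+(0)$. So these representations form a path-connected set.

It remains to join the two sets when $\cH^*\neq\emptyset$. Start with $a_i=b_i=\id$ and commuting parabolic elements $c_j$ of $\psl$ with the given signs and product $\id$. If $g\geqslant1$, move $a_1$ through rotations. If $g=0$, then $p_\pm\geqslant2$, so after reordering we may also arrange that $c_1c_2=\id$. We then conjugate $c_1$ and $c_2$ by rotations. In either case the path enters $\cH^*$.
\end{proof}

\section{Products of commutators}

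In this section $g\geqslant1$, and we study the open set
$$Z_n=\{\rho\in G^{2g}\mid W(\rho)>T^n\}.$$
Let $S$ be the closed surface of genus $g$, with one vertex, $2g$ edges and one face attached along the word $W$. Let $S^\circ$ be $S$ minus the center of the face. Let $\rho_F\in\tG^{2g}$ lift the holonomy of a hyperbolic structure on $S^\circ$ whose end is a funnel. We choose the orientation with $\tau(W)=2g-1$, and the lifts of the generators that have fixed points. Since $W(\rho_F)$ is hyperbolic, there is a point $z_F$ with $W(z_F)>z_F+2g-1$.

For $h\in\tG$ put $h^{(k)}(y)=h(ky)/k$. For $v\in(\frac1k\Z)^{2g}$, let $\rho_{k,v}$ be obtained by multiplying the $i$-th generator of $\rho_F$ by $T^{kv_i}$ and then applying $h\mapsto h^{(k)}$. Its image in $G^{2g}$ depends only on $k$ and on $v$ modulo $\Z^{2g}$, and has rotation vector $v$.

\begin{theorem}\label{thmZ}
The space $Z_n$ is non-empty if and only if $n\leqslant2g-2$. Its components are then the following, and they are pairwise distinct:
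\begin{enumerate}[(1)]
\item a component $Z^1$, containing every $\rho$ with $W(z)>z+n+1$ for some $z$;
\item the components $Z^{k,v}$ containing $\rho_{k,v}$, for $k\geqslant2$ with $kn=2g-2$ and $v\in(\frac1k\Z/\Z)^{2g}$.
\end{enumerate}
On $Z^{k,v}$ the rotation vector is $v$, and $\tau([a_1,b_1])=1/k$ if $g\geqslant2$. If $n=2g-2$, the rotation vector vanishes on $Z^1$.
\end{theorem}

\subsection{Chains}

A \emph{$k$-sequence} is a strictly increasing sequence $(X_j)_{j\in\Z}$ with $X_{j+k}=X_j+1$. It is a \emph{$k$-chain} for $\rho$ if
$$W(X_j)>X_{j+1}+n\quad\text{for all }j.$$
If $\rho$ has a $k$-chain, then $\rho\in Z_n$ and $\tau(W)\geqslant n+1/k$. Conversely, each $\rho\in Z_n$ has the chain $X_j=j/k$ for large $k$. If $W(\rho)(z)>z+kn+1$, then $X_j=(z+j)/k$ is a $k$-chain for $\rho^{(k)}$. In particular, $\rho_{k,v}$ has a $k$-chain when $kn=2g-2$.

The \emph{level} of a component of $Z_n$ is the least $k$ for which one of its elements has a $k$-chain. Applying Section \ref{traj} term by term, a chain has a trajectory $X^0,\dots,X^{4g}$, and each generator $h$ has four $k$-sequences $A,B,A',B'$ as in \eqref{AB}.

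\begin{lemma}\label{inter}
Let $C$ be a component of level $k\geqslant2$. For every $k$-chain of an element of $C$ and every generator $h$, each open interval $(A_j,A_{j+1})$ contains exactly one term of $B$.
\end{lemma}

\begin{proof}
Write $W=W_1huh^{-1}W_2$, where $u$ is a single letter. Then $X=W_2^{-1}h(A)$ and $B=u(A)$. With $f=T^nW_1^{-1}W_2^{-1}$, the chain condition is equivalent to
\begin{equation}\label{chain}
h(u(A_j))>f(h(A_{j+1}))\quad\text{for all }j.
\end{equation}
Neither $u$ nor $f$ involves $h$.

Suppose that one of the intervals $(A_j,A_{j+1}]$, say $(A_0,A_1]$, contains no term of $B$. Then we can decrease $h$ continuously, without changing it on $B$, until $h(A_1)$ is as close as we like to the original value $h(A_0)$. Condition \eqref{chain} persists, so we remain in $C$. At the end, $h(u(A_{-1}))>f(h(A_1))$. We may therefore delete $A_0+\Z$ from $A$ and obtain a $(k-1)$-chain, which is a contradiction.

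Since $B$ has $k$ terms in each period, each $(A_j,A_{j+1}]$ contains exactly one of them. Suppose that this term is $u(A_i)=A_{j+1}$. Increase $u$ slightly near $A_i+\Z$, keeping $A$ and $h$ fixed. This changes $f$ only slightly, so \eqref{chain} persists. As $k\geqslant2$, the interval $(A_j,A_{j+1}]$ now contains no term of $B$, which we have excluded.
\end{proof}

\begin{lemma}\label{upper}
If $C$ has level $k\geqslant2$, then $kn=2g-2$ and $C$ contains some $\rho_{k,v}$.
\end{lemma}

\begin{proof}
Take a $k$-chain of an element of $C$. By Lemma \ref{inter}, for each generator there is an integer $m$ with
$$A_{j+m}<B_j<A_{j+m+1},\qquad A'_{j+m}<B'_j<A'_{j+m+1}\qquad\text{for all }j.$$
Consider all tuples $(X^0,\dots,X^{4g})$ of $k$-sequences satisfying these inequalities and $X^0_j>X^{4g}_{j+1}+n$. They form a convex set. Piecewise linear interpolation of \eqref{AB} maps this set continuously to $Z_n$. The image lies in $C$, because the straight line from the original generators to their interpolations does not change the trajectory.

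The convex set is invariant under the affine map $(X^l_j)\mapsto(X^l_{j+1}-1/k)$, which has order $k$. By averaging, it contains a tuple of the form $X_j^l=(z^l+j)/k$. The corresponding generators commute with translation by $1/k$. Hence $C$ contains $\rho^{(k)}$ for a lift of some $(\rho,z)\in K:=K_{kn+1,0}$. By Proposition \ref{K}, $kn+1\leqslant2g-1$ and $K$ is path-connected.

Any path in $K$ starting at $(\rho,z)$ lifts, and gives a path in $C$ with $k$-chains $X_j=(z+j)/k$. A degenerate $\lambda_h$ would make $A$ and $B$ equal as sets, contrary to Lemma \ref{inter}. So no point of $K$ has a degenerate $\lambda_h$. But $\sum_h(\alpha'_h-\alpha_h)$ can be arbitrarily close to $2g-1$ with one $\lambda_h$ degenerate. Therefore $kn+1=2g-1$. Now $K$ contains $(\rho_F,z_F)$, and a path to this point leads to some $\rho_{k,v}\in C$.
\end{proof}

\subsection{Rigidity}

To separate the components, we spread a deformation out over an infinite cover of $S$. We regard elements of $\tG^{2g}$ as homomorphisms $\pi_1(S^\circ)\to\tG$.

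\begin{lemma}\label{rigid}
Let $k\geqslant1$ and $kn=2g-2$. Let $\{\rho_t\}_{t\in[0,1]}$ be a path in $\tG^{2g}$ with $\rho_0=\rho_{k,v}$ and $W(\rho_t)>T^n$ for all $t$. Then
\begin{enumerate}[(1)]
\item $\tau(W(\rho_1))\leqslant n+1/k$;
\item $\tau(\rho_1(\gamma))=\tau(\rho_0(\gamma))$ for each simple closed curve $\gamma\subset S^\circ$ that is not contractible in $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness, there is $\delta>0$ such that $\rho_{t_1}(w_1)\cdots\rho_{t_{4g}}(w_{4g})>T^n$ whenever the $t_l$ are within $\delta$ of one another. Let $\hat S$ be a cover of $S$, let $\hat S^\circ$ be the preimage of $S^\circ$, and let $E_0$ be a non-empty finite set of edges of $\hat S$. For an edge $e$ put
$$t(e)=\max(0,\,1-\delta\operatorname{dist}(e,E_0)),$$
where distinct edges of a common face are at distance one. Label $e$ by the value of $\rho_{t(e)}$ on the generator below it. As $\hat S^\circ$ retracts onto the $1$-skeleton, this defines a homomorphism $\psi:\pi_1(\hat S^\circ)\to\tG$. It agrees with $\rho_1$ on loops in $E_0$, and with $\rho_0$ on loops outside a compact subset of $\hat S$. Call a loop around a puncture \emph{positive} if it projects to a conjugate of $W$. Then $\psi$ sends each positive loop to an element greater than $T^n$.

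(1) Let $\hat S$ be the universal cover, and let $E_0$ be the boundary of one face. Let $\gamma$ bound a large disc containing $m$ punctures, and orient it as a product of $m$ positive loops. Then
$$\tau(\rho_0(\gamma))=\tau(\psi(\gamma))\geqslant\tau(W(\rho_1))+(m-1)n.$$
Formula \eqref{GB} for the disc with $m$ holes gives $m(2g-1)-k\tau(\rho_0(\gamma))=m-1$. So $\tau(\rho_0(\gamma))=mn+1/k$, and (1) follows.

(2) Let $\hat S$ be the open annulus associated with $\gamma$, and denote the closed lift of $\gamma$ again by $\gamma$. Let $E_0$ contain the edges of all faces meeting $\gamma$. Take simple closed curves $\gamma_\pm$ parallel to $\gamma$, far out in the two ends, with $m_\pm$ punctures between $\gamma$ and $\gamma_\pm$. Name the ends so that $\gamma_+$ is the product of $\gamma$ and $m_+$ positive loops, while $\gamma_-$ is the product of $\gamma$ and $m_-$ inverses of positive loops. Evaluating $\psi$ gives
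$$\tau(\rho_0(\gamma_-))+m_-n\ \leqslant\ \tau(\rho_1(\gamma))\ \leqslant\ \tau(\rho_0(\gamma_+))-m_+n.$$
Formula \eqref{GB} for the two annuli with holes gives
$$m_\pm(2g-1)\pm k\big(\tau(\rho_0(\gamma))-\tau(\rho_0(\gamma_\pm))\big)=m_\pm,$$
that is, $\tau(\rho_0(\gamma_\pm))=\tau(\rho_0(\gamma))\pm m_\pm n$. So both bounds equal $\tau(\rho_0(\gamma))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmZ}]
The elements with a $1$-chain form the image of $K_{n+1,0}$. By Proposition \ref{K}, there is one component of level $1$ if $n\leqslant2g-2$, and none otherwise. By Lemma \ref{upper}, each other component is some $Z^{k,v}$, and then again $n\leqslant2g-2$. Components of $Z_n$ are path-connected, so Lemma \ref{rigid}(1) shows that $Z^{k,v}$ has level exactly $k$. Lemma \ref{rigid}(2), applied to the generators, gives the statements on rotation vectors. The listed components are therefore distinct. For $g\geqslant2$ the lemma also applies to $[a_1,b_1]$, whose translation number at $\rho_{k,v}$ is $1/k$ by \eqref{GB}.
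\end{proof}

\section{Constant signs and exotic components}

By symmetry, it remains to treat $s=(-1,\dots,-1)$. In this case
\begin{equation}\label{Mconst}
M=\{(\rho,x)\mid W>T^n,\ \nu+\ell_->-n\}.
\end{equation}
If $g\geqslant1$ and $n\geqslant0$, then $W>T^n$ forces $\nu\geqslant1$, so $M=Z_n\times\mathbb T^p$. We then denote by $\cH^1$ and $\cH^{k,v}$ the components of $\cH^*$ corresponding to $Z^1$ and $Z^{k,v}$. When $g=1$ and $n=0$, we also write $Z^{1,0}=Z^1$ and $\cH^{1,0}=\cH^1$.

\subsection{Representations with a global fixed point}

\begin{proposition}\label{dense}
Let $g\geqslant1$, $n=0$ and $s=(-1,\dots,-1)$. Then $\cH^*$ is dense in $\cH_0^s$. If $g=1$, the representations with a global fixed point, together with $\bigcup_{k\geqslant1}\cH^{k,0}$, form a connected set.
\end{proposition}

Let $Y$ be the set of $\rho\in G^{2g}$ that fix $0$ and satisfy $W\in\Par^+(0)$. For the proposition we need the following lemma. Its first part adapts the idea of blowing up a leaf to create holonomy, used for $C^0$ foliations in \cite{KR}.

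\begin{lemma}\label{Y}
\begin{enumerate}[(1)]
\item Every $\rho\in Y$ is a limit of elements of $Z_0$ with rotation vector $0$.
\item If $g=1$, some $\rho\in Y$ lies in the closure of $Z^{k,0}$ for every $k\geqslant1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Define an action $\rho^\sharp$ as follows. On $[0,\frac12]$ it is a rescaled copy of $\rho$. On $(\frac12,1)$, identified increasingly with $\R$, the pair $(a_1,b_1)$ acts as $\rho_F$ does in genus one, and the other generators act trivially. Collapsing $[\frac12,1]$ semi-conjugates $\rho^\sharp$ to $\rho$. By Lemma \ref{semi}, $\rho$ is a limit of conjugates of $\rho^\sharp$, so it suffices to approximate $\rho^\sharp$.

For $\rho^\sharp$, take lifts fixing $0$ and put $b=b_1$, $u=a_1^{-1}$ and $f=a_1^{-1}\big(\prod_{i\geqslant2}[a_i,b_i]\big)^{-1}$. The inequality $W>\id$ is equivalent to $bu>fb$. The latter holds everywhere except at the global fixed points $0$ and $\frac12$ modulo $\Z$, where there is equality. Let $q$ be one of these two points.

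We claim that there are points $\xi,\eta$ on opposite sides of $q$, and arbitrarily close to $q$, with $u(\xi)>\xi$ and $f(\eta)<\eta$. Indeed, $bu(y)>fb(y)$ implies $u(y)>y$ or $f(b(y))<b(y)$. So points of at least one of the two kinds accumulate at $q$ from the side of $(0,\frac12)$. On the other side, $u=f$ acts as a lift with fixed points of a hyperbolic element, and points of both kinds accumulate at $q$.

Choose $\xi<\xi'<u(\xi)$ and $f(\eta)<\eta'<\eta$, and $\psi\in\tG$ with $\psi(\xi)=\eta-1$ and $\psi(\xi')=\eta'$. For $y\in[\xi,\xi+1]$,
$$f\psi(y)\leqslant f(\eta)<\eta'=\psi(\xi')<\psi u(y).$$
Thus $\psi u>f\psi$, and the same holds for $T\psi$. Put
$$b'=\max(b,\psi)\ \text{ if }\xi<q<\eta,\qquad b'=\min(b,T\psi)\ \text{ if }\eta<q<\xi.$$
In the first case $\xi'<q<\eta'$, so $b'(q)=\psi(q)$, and $b'=b$ outside $[\xi,b^{-1}(\eta)]+\Z$. In the second case $T\psi(q)<\eta<q$, so $b'(q)=T\psi(q)$, and $b'=b$ outside $[b^{-1}(\eta'),\xi']+\Z$. In both cases $b'$ is a small perturbation of $b$ supported near $q$. We have $b'u>fb'$ wherever $bu>fb$, and also at $q$, because $u(q)=q$. Doing this at both points gives an element of $Z_0$ close to $\rho^\sharp$. Each of its generators still has fixed points in $(\frac12,1)$.

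(2) For $t\geqslant0$, let $\rho_t$ consist of the lifts with fixed points of
$$\begin{bmatrix}2&0\\0&1/2\end{bmatrix}\quad\text{and}\quad\begin{bmatrix}1&1\\t&1+t\end{bmatrix}.$$
The commutator has trace $2-9t/4$, and it is positive parabolic at $t=0$. So $\rho_0\in Y$. By continuity, $\tau(W)\in(0,1)$ for $0<t<16/9$, and $\tau(W)=1$ for $t\geqslant16/9$. For $t>16/9$ the commutator is hyperbolic, so there is a $1$-chain. Hence $\rho_t\in Z^1$ for all $t>0$. Applying $h\mapsto h^{(k)}$ to a lifted path in $Z^1$ from $\rho_t$ to $\rho_F$ shows that $\rho_t^{(k)}$ lies in some $Z^{k,v}$, and $v=0$ since its generators have fixed points.

So $\rho_0^{(k)}$ is in the closure of $Z^{k,0}$. Collapsing $[\frac1k,1]$ semi-conjugates it to $\rho_0$. Since $G$ is connected, $Z^{k,0}$ is invariant under conjugation. By Lemma \ref{semi}, its closure contains $\rho_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
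Let $\phi$ have a global fixed point. After conjugating by a rotation, this point is $0$. By \eqref{fact}, $\phi$ lies over $(\rho,0)$ with $\rho\in Y$. Lemmas \ref{Y}(1) and \ref{over}(3) show that $\phi$ is in the closure of $\cH^*$, and in that of $\bigcup_k\cH^{k,0}$ if $g=1$. Conversely, some $\phi$ lies over $(\rho,0)$ for each $\rho\in Y$, because linear interpolation between $\id$ and $W^{-1}$ gives a factorization \eqref{fact}. So for $g=1$, by Lemmas \ref{Y}(2) and \ref{over}(3), one representation with a global fixed point lies in the closure of every $\cH^{k,0}$. Connectedness follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{main2} and \ref{main3}]
The stated conditions imply $\cH_n^s\supset\cR^s_n\neq\emptyset$ by \cite{RY}. By Theorem \ref{mixed} and symmetry, it remains to consider $g=0$ and $s=(-1,\dots,-1)$. There is no global fixed point, because a product of elements of $\Par^-(x)$ is not $\id$. Since $W=\id$, \eqref{Mconst} shows that $M$ is empty for $n\geqslant0$, and that $M\cong K_{-n,p-1}$ for $n<0$. By Proposition \ref{K}, $\cH_n^s$ is non-empty only for $2-p\leqslant n\leqslant-1$, and is then weakly equivalent to $S^1\times\mathbb T^{p-1}_{(p-2+n)}$. This range consists of \eqref{MW} and the case $n=-1$ of \eqref{exc}. After reversing all signs, the homotopy type is the one in Theorem \ref{main3}.
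\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Again \eqref{MW} is sufficient by \cite{RY}, and we may assume that $s=(-1,\dots,-1)$. Then \eqref{MW} reads $\chi(\Sigma)\leqslant n\leqslant2g-2$. It holds for $n=0$. For $n\neq0$ it is necessary by \eqref{Mconst}, Theorem \ref{thmZ} and the bound $\nu+\ell_-\leqslant2g+p-1$. We consider four ranges of $n$.

\emph{Case $n=\chi(\Sigma)$.} By Theorem \ref{BIW} and Lemma \ref{semi}, each $\phi\in\cH_n^s$ is joined, through its conjugates, to one fixed Fuchsian representation. So $\cH_n^s$ is path-connected.

\emph{Case $\chi(\Sigma)<n<0$.} By Lemma \ref{codim}, $M'=M\cap\{\nu\geqslant2g-1\}$ is dense in $M$. Since $-n\leqslant2g+p-3$, inequality \eqref{low} holds whenever $\nu\geqslant2g-1$ and the $p-1$ terms of $\ell_-$ are all at least $1-1/p$. Keeping $(\rho,x_p)$ fixed, we can therefore move any point within $M'$ until these terms all equal $1-1/p$: first increase the smaller ones, and then decrease the larger ones. The resulting points form a copy of $(Z_n\times S^1)\cap\{\nu\geqslant2g-1\}$, which is connected by Theorem \ref{thmZ} and Lemma \ref{codim}. So $M$ and $\cH_n^s$ are path-connected.

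\emph{Case $n>0$.} Here $g\geqslant2$, and the components of $\cH_n^s=\cH^*$ are $\cH^1$ and the $\cH^{k,v}$. By Lemma \ref{over}(1), the rotation vector on $\cH^{k,v}$ is $v$. Suppose that $\cH^{k,v}$ meets $\cR_n^s$. By Lemma \ref{over}(2), the open set $Z^{k,v}$ meets $\psl^{2g}$. Then $\tau([a_1,b_1])=1/k$ on a non-empty open subset of $\psl^2$. This is impossible, since the trace of the commutator is a non-constant analytic function. Hence $\cH^1$ is the principal component, and the $\cH^{k,v}$ are the exotic ones.

\emph{Case $n=0$.} If $g\geqslant2$, then $\cH^*$ is connected by Theorem \ref{thmZ} and dense by Proposition \ref{dense}. So $\cH_0^s$ is connected. Let $g=1$. The rotation vector is $v$ on $\cH^{k,v}$ by Lemma \ref{over}(1), and it is $0$ on representations with a global fixed point. Being continuous with values in $(\mathbb Q/\Z)^2$, it is constant on connected subsets of $\cH_0^s$. Its zero set is connected by Proposition \ref{dense}, and so is a component. This component is the principal one, because it contains the $\psl$-representation given by the pair $\rho_0$ from the proof of Lemma \ref{Y}(2) and $c_j=W(\rho_0)^{-1/p}$. Every other component lies in $\cH^*$, so the exotic components are exactly the $\cH^{k,v}$ with $v\neq0$.
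\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
For each of the $2^p$ signs, \eqref{MW} has $4g+p-3$ solutions $n$. For $g=0$, condition \eqref{exc} adds $2p+2$ pairs $(n,s)$. For $g\geqslant1$, each of the two constant signs adds the exotic components listed in Theorem \ref{main1}.
\end{proof}

\end{document}
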